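\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\spin}{spin}

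\title{Cuspidal representations attached to distinguished unipotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over any number field, every distinguished nilpotent orbit of a split simple group is the maximal orbit of a cuspidal automorphic representation. For symplectic groups and their double covers, the rational form of the orbit can also be prescribed. On classical groups the cusp forms are built by an iterated automorphic descent that adds one Jordan block at a time. The main step shows that a chain of vanishing central $L$-values produces a residual representation with a single cuspidal exponent, and that its descent is nonzero and cuspidal. We compute the parameter of this descent at the unramified places. The endoscopic classification is not used.
\end{abstract}

\section{Introduction}

\subsection{Background}
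A basic invariant of an automorphic representation is the set of unipotent orbits along which it has a nonzero Fourier coefficient. This paper asks which orbits can be the largest such orbit for a cuspidal representation.

Let $F$ be a number field with adele ring $\A$, and fix a nontrivial character $\psi$ of $F\backslash\A$. Let $G$ be a split reductive group, with Lie algebra $\fg$ and a nondegenerate invariant form $\kappa$. Complete a nilpotent element $f\in\fg(F)$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$, and grade $\fg$ by the eigenvalues of $h$. Put $N_f=\exp\fg_{\geq2}$ and $\psi_f(\exp x)=\psi(\kappa(f,x))$. The corresponding Fourier coefficient is
\begin{equation}\label{fc}
 \cF_f(\varphi)(g)=\int_{N_f(F)\backslash N_f(\A)}\varphi(ug)\,\overline{\psi_f(u)}\,du .
\end{equation}
An automorphic representation $\pi$ \emph{supports} $f$ if $\cF_f$ is nonzero on $\pi$. It is \emph{attached to} a geometric nilpotent orbit $\cO$ if it supports some element of $\cO(F)$, and every element that it supports lies in the closure of $\cO$.

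Cuspidality restricts these orbits. A maximal rational orbit supported by a cuspidal representation does not meet the Levi subalgebra of any proper parabolic subgroup defined over $F$. After work on symplectic groups in \cite{GRS03,JL15}, this was proved in general in \cite[\S8]{GGS21}, confirming conjectures of Ginzburg \cite[\S4]{Gin06}. The geometric orbits all of whose rational forms satisfy this restriction are the \emph{distinguished} orbits of Bala and Carter. For $\Sp_{2n}$ they are the partitions into distinct even parts. For $\SO_n$ they are the partitions into distinct odd parts. We show that all of them occur.

\subsection{Main theorems}

\begin{theorem}\label{thmA}
Let $G$ be a split, simply connected, almost simple group over a number field $F$, and let $\cO$ be a distinguished nilpotent orbit. Then there is an irreducible cuspidal automorphic representation of $G(\A)$ attached to $\cO$.
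\end{theorem}

For symplectic groups we can prescribe the rational orbit, and we can also work on the metaplectic double cover.

\begin{theorem}\label{thmB}
Let $f\in\mathfrak{sp}_{2n}(F)$ be nilpotent, with Jordan blocks of distinct even lengths. Then $\Sp_{2n}(\A)$ has an irreducible cuspidal representation that supports $f$ and is attached to the orbit of $f$. The group $\Mp_{2n}(\A)$ has a genuine one with the same properties.
\end{theorem}

The usual way to obtain such a cusp form is to globalize a supercuspidal representation with the required wave-front set. For exceptional groups, known results on depth zero representations suffice for this. For classical groups of large rank we know of no such supply of local representations, and over a totally imaginary field there are no Archimedean discrete series to replace them. The classical groups are therefore the main case, and our construction for them is global.

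Write $\tau[m]$ for the Arthur parameter formed from a cuspidal representation $\tau$ of a general linear group and the $m$-dimensional representation of $\mathrm{SL}_2$. We use self-dual representations $\tau_1,\dots,\tau_r$ with
\begin{equation}\label{zeros}
 L(\tfrac12,\tau_b\times\tau_{b+1})=0\qquad(1\leq b<r).
\end{equation}
Up to a quadratic twist and a summand of dimension one, a step of the construction changes the parameter by
\[
 \bigoplus_{b=2}^r\tau_b[b-1]\ \xrightarrow{\ \text{residue}\ }\ \bigoplus_{b=1}^r\tau_b[b+1]\ \xrightarrow{\ \text{descent}\ }\ \bigoplus_{b=1}^r\tau_b[b].
\]
The zeros \eqref{zeros} leave the residual representation with only one cuspidal exponent, and this forces the descent to be cuspidal. The step adds a Jordan block of length $\sum_b\deg\tau_b$, with any chosen rational form. The precise statement is Theorem~\ref{descent}.

For $r=1$ and a trivial starting group, this step is the descent of Ginzburg, Rallis and Soudry \cite{GRS99,GRS11}. Descents with an additional cuspidal representation of a classical group were studied by Jiang and Zhang \cite{JZ20}. Fourier coefficients of residual representations, and cuspidality of Arthur packets, were studied by Jiang and Liu \cite{JLa,JLb}. The principle that a central zero can force cuspidality goes back to the Saito--Kurokawa lifting \cite{PS83}, and appears in general form in the work of M\oe glin \cite[\S7.4]{Moe}. Our starting point is the paper of Hou and Lei \cite{HL}. They show that a descent of a degenerate Eisenstein series on $\Sp_{2n}$ is again a degenerate Eisenstein series, and they propose iterating it to find maximal Fourier coefficients. Proposition~\ref{unram} is an analogue of their local result for a single Jordan block.

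Section 2 sets up notation and recalls the general results that we need. Section 3 constructs the residual representation and states the descent theorem. Section 4 computes the descent at unramified places and produces the zeros \eqref{zeros} from local root numbers. Section 5 proves the descent theorem and deduces Theorems~\ref{thmA} and~\ref{thmB}.

\section{Preliminaries}

\subsection{Groups}
Let $V$ be a symplectic space or a split quadratic space over $F$. We write $G(V)$ for $\Sp(V)$, $\Mp(V)$ or $\SO(V)$. The \emph{dual type} of $G(V)$ is orthogonal for $\Sp$ and even $\SO$, and symplectic for $\Mp$ and odd $\SO$. Representations of $\Mp$ are genuine.

For $a\in F^\times$, let $\chi_a$ be the associated quadratic character, and let $\omega_a$ be the Weil representation for $\psi(a\,\cdot)$. Let $\gamma_a$ be the genuine character of the double cover of $\GL_k$ that occurs in the formulas for $\omega_a$. Then $\gamma_a=\gamma_1\chi_a$ and $\gamma_a^2=\chi_{-1}$. When we induce to $\Mp$, representations of $\GL_k$ are multiplied by $\gamma_1$. Induction and Jacquet functors are normalized, and $\nu=|\det|$.

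We use smooth automorphic forms and the theory of Eisenstein series in \cite{MW95,Lap08,BL24}. The \emph{cuspidal components} of a form are the cuspidal projections of its constant terms along the standard parabolic subgroups. They determine the form. They also determine the order of a pole of an Eisenstein series.

\subsection{Parameters}
Consider a subquotient of the unramified principal series of $G(V)$ induced from $\mu_1\otimes\dots\otimes\mu_n$. Its \emph{parameter} is the multiset $\{\mu_i^{\pm1}\}$, with one more trivial character when $G(V)=\Sp(V)$. For a character $\mu$, define the \emph{block}
\[
 \mu[m]=\{\mu\nu^{-(m-1)/2},\ \mu\nu^{-(m-3)/2},\ \dots,\ \mu\nu^{(m-1)/2}\},\qquad \mu[0]=\emptyset .
\]
If $\tau_v$ is an unramified representation of $\GL_d$, let $\tau_v[m]$ be the union of the blocks $\mu[m]$ over its $d$ Satake characters. An irreducible automorphic representation has parameter $\bigoplus_j\tau_j[m_j]$ if this is its parameter at almost every place.

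A self-dual cuspidal representation $\tau$ of $\GL_d(\A)$ is symplectic or orthogonal, according as $L^S(s,\tau,\wedge^2)$ or $L^S(s,\tau,\mathrm{Sym}^2)$ has a pole at $s=1$. In the symplectic case, $d$ is even and the central character $\omega_\tau$ is trivial, so the Satake characters come in pairs $\mu,\mu^{-1}$. The type of $\tau[m]$ is that of $\tau$ for odd $m$, and the opposite type for even $m$. All parameters in this paper have the form
\begin{equation}\label{param}
 \Psi=\bigoplus_j\tau_j[m_j]\ (\oplus\,\chi[1]).
\end{equation}
Here each $\tau_j$ is self-dual, and each $\tau_j[m_j]$ has the dual type of $G(V)$. The last term is present exactly when the dual type is orthogonal. The product of all members of a parameter is trivial, so $\chi=\prod_j\omega_{\tau_j}^{m_j}$. Put $d(\Psi)=\sum_{m_j\geq1}\deg\tau_j$.

\begin{definition}
A \emph{ladder} is a sequence $\tau_1,\dots,\tau_r$ of self-dual cuspidal representations, of degrees $d_b\geq2$ and of alternating types, such that:
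\begin{enumerate}
\item[(L1)] the $\tau_b$ are pairwise nonisomorphic and everywhere tempered;
\item[(L2)] for $i<j$ and every place $v$, the factor $L_v(s,\tau_i\times\tau_j)$ is regular at $s=(i-j)/2$;
\item[(L3)] $L(\frac12,\tau_b\times\tau_{b+1})=0$ for $1\leq b<r$.
\end{enumerate}
\end{definition}

These conditions are preserved if all the $\tau_b$ are twisted by the same quadratic character. For $i\neq j$, let $M_{ij}(x)$ be the global intertwining operator that interchanges the factors of $\tau_i\nu^{y+x}\otimes\tau_j\nu^y$.

\begin{lemma}\label{swap}
For a ladder, $M_{ij}(x)$ is holomorphic at every real $x>0$. If $|i-j|=1$, then $M_{ij}(\frac12)=0$.
\end{lemma}
\begin{proof}
On vectors unramified outside $S$, the operator is $L^S(x,\tau_i\times\tau_j)/L^S(x+1,\tau_i\times\tau_j)$ times the local operators at $S$. By (L1), the numerator is holomorphic at real $x$, and the denominator and the local operators converge absolutely for $x>0$. The last assertion follows from (L3).
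\end{proof}

\subsection{Unipotent orbits and Fourier coefficients}
At a finite place, a smooth representation \emph{supports} $f$ if its twisted Jacquet module for $(N_f,\psi_f)$ is nonzero. If an irreducible automorphic representation supports $f$, so do its finite local components. We use the following three facts, for linear groups and for $\Mp$.

\begin{enumerate}
\item[(F1)] \emph{Root exchange} \cite[Lemma~2.2]{GRS99}, \cite[Lemma~7.1]{GRS11}. Let $\mathfrak c\oplus\mathfrak x\oplus\mathfrak y$ be the Lie algebra of a unipotent subgroup, with all brackets in $\mathfrak c$. Let $\phi$ be a linear form on it that vanishes on $\mathfrak x\oplus\mathfrak y$. Suppose that $\phi([\cdot,\cdot])$ vanishes on $\mathfrak c\oplus\mathfrak x$ and on $\mathfrak c\oplus\mathfrak y$, and pairs $\mathfrak x$ perfectly with $\mathfrak y$. Then the $\psi\circ\phi$-coefficients along these two subalgebras vanish on the same automorphic representations. At a finite place, integration over $\mathfrak x$ is an isomorphism from the first twisted Jacquet module to the second.

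\item[(F2)] \emph{Constant terms} \cite[Theorem~C]{GGS17}, \cite{GGKPS}. Let $P=MN$ be a parabolic subgroup, and let $f\in\Lie M$ be an even nilpotent element of $\Lie M$. If the constant terms of $\pi$ along $N$ support $f$ as functions on $M$, then $\pi$ supports $f$.

\item[(F3)] \emph{Induced representations} \cite[I.16, II.1.3]{MW87}, \cite{Pat15}. Let $\delta$ be an irreducible representation of $M(F_v)$, where $v$ is finite. Every nilpotent element supported by a subquotient of $\Ind_P^G\delta$ is $G(F_v)$-conjugate to an element of $x_0+\Lie N$, with $x_0$ in the closure of the wave-front set of $\delta$. For a character $\delta$, this means $x_0=0$.
\end{enumerate}

A \emph{row} of length $\lambda$ is a space $R$ of dimension $\lambda$ with an element $f_R\in\fg(R)$ that has a single nilpotent Jordan block. The space is symplectic if $\lambda$ is even, and quadratic if $\lambda$ is odd. Write $-R$ for the same row with the form negated.

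Let $V=R\perp V'$ with $\lambda\geq2$. Grade $\fg(V)$ by a neutral element for $f_R$, and put $U_R=\exp\fg_{\geq1}$. If $\lambda$ is odd, let $\omega_R$ be the character $\psi_{f_R}$ of $U_R$. If $\lambda$ is even, then $U_R$ maps onto the Heisenberg group of $V'$. In that case let $\omega_R$ be the Weil representation $\omega_\alpha$, extended so that $N_{f_R}$ acts by $\psi_{f_R}$. The square class of $\alpha$ depends only on $R$.

The \emph{descent} $D_R(\Pi)$ of an automorphic representation $\Pi$ of $G(V)$ is spanned by the functions
\[
 g\longmapsto\int_{U_R(F)\backslash U_R(\A)}\varphi(ug)\,\overline{\theta(ug)}\,du
\]
on $G(V')$. Here $\varphi\in\Pi$, and $\theta$ is $\psi_{f_R}$ or a theta function in $\omega_R$. Locally, $D_R(\Pi)=(\Pi\otimes\overline{\omega_R})_{U_R}$, which is an exact functor. In both settings, $D_R(\Pi)\neq0$ exactly when $\Pi$ supports $f_R$. The descent interchanges $\Sp$ with $\Mp$, and even $\SO$ with odd $\SO$.

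\section{Fourier coefficients of the residual Eisenstein series}

We begin with two properties of $D_R$. For symplectic groups the first is the identity for composite partitions in \cite{GRS03,JL15}. The second is the constant term computation of \cite[Chapter~7]{GRS11}. We give proofs that cover all four families.

\begin{lemma}\label{composite}
Let $V=R\perp V'$, where $R$ has length $\lambda\geq2$. Let $f'\in\fg(V')$ be nilpotent, with Jordan blocks of length at most $\lambda$ and of the same parity as $\lambda$. An automorphic representation $\Pi$ supports $f_R+f'$ if and only if $D_R(\Pi)$ supports $f'$.
\end{lemma}
\begin{proof}
Put $f=f_R+f'$. Write $\fg(V)=\fg(R)\oplus\fg(V')\oplus\fm$, with $\fm\cong R\otimes V'$. Let $\fm_{i,j}=R_i\otimes V'_j$ be the weight spaces for the two neutral elements. Both $i$ and $j$ have the parity of $\lambda-1$, and $|j|\leq\lambda-1$.

Consider odd functions $a$ on the set of weights of $V'$ such that $a(j)\equiv j\pmod2$ and $a(j+2)-a(j)\in\{0,-2\}$. Put
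\[
 \fn_a=\fg(R)_{\geq2}\oplus\fg(V')_{\geq2}\oplus\bigoplus_{i>a(j)}\fm_{i,j}.
\]
The first two summands preserve the third, since $a$ is nonincreasing. Take two summands $\fm_{i,j}$ and $\fm_{i',j'}$ of $\fn_a$. Their bracket has a component in $\fg(R)$ only if $j'=-j$, and then $i+i'\geq4$. It has a component in $\fg(V')$ only if $i'=-i$. In that case $a(-j')-a(j)\geq4$, so $j+j'\geq4$. Thus $\fn_a$ is a nilpotent subalgebra, and $\kappa(f,\cdot)$ is a character of it. Let $\cF_a$ be the corresponding coefficient.

For $a(j)=-j$ we have $\cF_a=\cF_f$. If $\lambda$ is odd and $a=0$, then $\cF_a$ is the $f'$-coefficient of the descent. If $\lambda$ is even, unfold the theta function using the Lagrangian $\bigoplus_{j>0}V'_j$. This expresses the $f'$-coefficient of the descent as the integral of $\cF_a$, with $a(j)=-\operatorname{sign}(j)$, against an arbitrary Schwartz function. It remains to show that the vanishing of $\cF_a$ on $\Pi$ does not depend on $a$.

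Suppose that $a$ is not the function $-j$. Let $j\geq2$ be the largest weight with $a(j)=a(j-2)$, and put $i=a(j)$. Lower $a(j)$ by $2$ and raise $a(-j)$ by $2$. This gives another permitted function, and it replaces $\fm_{2-i,-j}$ by $\fm_{i,j}$ in $\fn_a$. Since $i-2\geq-j\geq1-\lambda$, the element $f_R$ maps $\fm_{i,j}$ isomorphically onto $\fm_{i-2,j}$. Hence $\kappa(f,[\cdot,\cdot])$ pairs the two exchanged spaces perfectly, and (F1) applies. After finitely many such steps we reach $a(j)=-j$.
\end{proof}

Let $X\subset V'$ be a nonzero isotropic subspace. Let $N_X$ and $N_X'$ be the unipotent radicals of its stabilizers in $G(V)$ and $G(V')$. Write $r_X$ for either Jacquet functor. The space $X^\perp/X$, formed inside $V$, still contains $R$.

\begin{lemma}\label{tower}
Suppose that $\Pi$ supports no row of length $\lambda+2$.
\begin{enumerate}
\item[(a)] Let $\Pi$ be automorphic. If $D_R$ annihilates the constant terms of $\Pi$ along $N_X$, viewed as functions on $G(X^\perp/X)$, then the constant terms of $D_R(\Pi)$ along $N'_X$ vanish.
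\item[(b)] Let $\Pi$ be a smooth representation at a finite place. Then
\[
 r_X(D_R\Pi)\cong\nu^{1/2}\,\overline{\gamma_\alpha}\otimes D_R(r_X\Pi).
\]
The twist is on $\GL(X)$, and $\gamma_\alpha$ is omitted when $\lambda$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e_1,\dots,e_\lambda$ be a weight basis of $R$, in decreasing order of weight, and put $p=\lceil\lambda/2\rceil$. Choose an isotropic subspace of $V'$ dual to $X$. Then $A_i=\Hom(X,Fe_i)$ and $B_i=\Hom(Fe_i,X)$ are subspaces of $\fg(V)$, and
\[
 \Lie N_X=\Lie N'_X\oplus B_1\oplus\dots\oplus B_\lambda .
\]
The algebra $\Lie U_R$ contains $A_i$ for $i\leq\lambda/2$ and $B_i$ for $i>p$.

The constant term of the descent is an integral over $U_RN'_X$. If $\lambda$ is even, realize $\omega_R$ on Schwartz functions on $A_p$ with values in the Weil representation for $X^\perp/X$. Unfolding then removes $A_p$ from the group of integration. So in both cases we are left with $A_1,\dots,A_{p-1}$ and $B_{p+1},\dots,B_\lambda$.

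For $j<m$, the bracket $[A_j,B_m]$ lies in $\fg(R)_{2(m-j)}$. The form $\kappa(f_R,[\cdot,\cdot])$ pairs $A_j$ perfectly with $B_{j+1}$, and it vanishes on all other brackets that involve these spaces. By (F1), we may exchange $A_i$ for $B_{i+1}$, for $i=p-1,\dots,1$ in turn. The resulting functional is $D_R$ for $X^\perp/X$, composed with the integration over all of $N_X$ except $B_1$.

Now expand along $B_1\cong X$. The trivial character gives $D_R$ of the constant term along $N_X$. Consider a nontrivial character, with kernel $X_1\subset X$. It extends $R$ to a row $R_1$ of length $\lambda+2$, whose first basis vector lies in $X\setminus X_1$. The corresponding term is exactly the functional obtained by applying the preceding exchanges to the pair $(R_1,X_1)$. It vanishes because $D_{R_1}(\Pi)=0$. This proves (a).

Locally, the same steps are isomorphisms of coinvariants, and we only have to follow the action of $\GL(X)$. Conjugation on $A_i$ has modulus $\nu^{-1}$, so each exchange contributes $\nu^{-1}$. The removal of $A_p$ contributes $\nu^{-1}$ times the factor $\nu^{1/2}\overline{\gamma_\alpha}$ from the Weil representation. For either parity the total power is $\nu^{-(\lambda-1)/2}$. The normalizations of the two Jacquet functors differ by $\nu^{\lambda/2}$. This proves (b).
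\end{proof}

We now fix the following data for the rest of the section.
\begin{enumerate}
\item[(D1)] A group $G(V_0)$, with $\dim V_0\geq4$ in the even orthogonal case.
\item[(D2)] A ladder $\tau_1,\dots,\tau_r$, in which the type of $\tau_1$ is opposite to the dual type of $G(V_0)$. The number $\lambda=\sum_bd_b$ is even if $V_0$ is symplectic, and odd if $V_0$ is quadratic.
\item[(D3)] An irreducible cuspidal representation $\sigma$ of $G(V_0)$ with parameter $\bigoplus_{b=2}^r\tau_b[b-1]\,(\oplus\,\chi[1])$. If $\chi$ is present, we assume $L(\frac12,\tau_1\otimes\chi)\neq0$.
\item[(D4)] A nilpotent element $f_0$ supported by $\sigma$, with Jordan blocks of length at most $\lambda$ and of the same parity as $\lambda$.
\end{enumerate}
In the even orthogonal case, replace $\sigma$ by its sum with its conjugate under the full orthogonal group. The conjugate has the same parameter. It also supports $f_0$, because $f_0$ commutes with an isometry of determinant $-1$.

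For $1\leq b\leq r+1$, consider the group of the same family as $G(V_0)$ that has a standard parabolic subgroup $Q_b$ with Levi factor $\GL_{d_b}\times\dots\times\GL_{d_r}\times G(V_0)$. Let $\cE_b$ be the space of automorphic forms on this group whose cuspidal components vanish except along $Q_b$, where they lie in
\begin{equation}\label{exponent}
 \Ind_{Q_b}\bigl(\tau_b\nu^{-b/2}\otimes\tau_{b+1}\nu^{-(b+1)/2}\otimes\dots\otimes\tau_r\nu^{-r/2}\otimes\sigma\bigr).
\end{equation}
All the exponents are negative, so these forms are square integrable \cite[I.4.11]{MW95}. Hence $\cE_b$ is a direct sum of irreducible representations, each with parameter
\[
 \Psi_b=\bigoplus_{j<b}\tau_j[j-1]\oplus\bigoplus_{j\geq b}\tau_j[j+1]\ (\oplus\,\chi[1]).
\]
Note that
\begin{equation}\label{drop}
 d(\Psi_1)=\lambda,\qquad d(\Psi_b)=\lambda-d_1\leq\lambda-2\quad(b\geq2).
\end{equation}

\begin{proposition}\label{residue}
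The spaces $\cE_b$ are nonzero.
\end{proposition}
\begin{proof}
We use downward induction, starting from $\cE_{r+1}=\sigma$. Let $\Pi\subset\cE_{b+1}$ be irreducible. Let $E(\phi_s)$ be the Eisenstein series of a holomorphic section $\phi_s$ of $\Ind(\tau_b\nu^s\otimes\Pi)$, and let $M(s)$ be the standard intertwining operator on this representation.

We first show that $M(s)$ has a pole at $s=b/2$. By the Gindikin--Karpelevich formula (see \cite{Gao18} for $\Mp$), it is the product of the local operators at a finite set $S$ with
\begin{equation}\label{GK}
 \frac{L^S(2s,\tau_b,\varrho)}{L^S(2s+1,\tau_b,\varrho)}\ \prod_{\tau[m]\subset\Psi_{b+1}}\frac{L^S(s-\frac{m-1}2,\tau_b\times\tau)}{L^S(s+\frac{m+1}2,\tau_b\times\tau)} .
\end{equation}
The product is over the summands with $m\geq1$. Here $\varrho=\wedge^2$ if the dual type is orthogonal, and $\varrho=\mathrm{Sym}^2$ otherwise. At $s=b/2$ all the denominators converge absolutely. The numerators behave as follows.
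\begin{itemize}
\item If $b=1$, then $L^S(2s,\tau_1,\varrho)$ has a pole by (D2). If $b\geq2$, this factor converges absolutely, and the summand $\tau_b[b-1]$ gives the pole of $L^S(\cdot,\tau_b\times\tau_b)$ at $1$.
\item For $j<b$, the summand $\tau_j[j-1]$ gives a value at $1+(b-j)/2>1$, which is nonzero.
\item For $j>b$, the summand $\tau_j[j+1]$ gives $L^S(\frac{b-j}2,\tau_b\times\tau_j)$. The complete $L$-function is nonzero at this point, by the functional equation. So is the partial one, by (L2).
\item The summand $\chi[1]$ gives $L^S(\frac b2,\tau_b\otimes\chi)$. This is nonzero by (D3) if $b=1$, and by the nonvanishing of standard $L$-functions on $\Re(s)\geq1$ if $b\geq2$.
\end{itemize}
Thus \eqref{GK} has a pole. At the places in $S$, choose sections supported in the open Bruhat cell for which the local integral, evaluated at a suitable point, is a nonzero constant. Then $M(s)\phi_s$ has a pole at $b/2$, of some order $n\geq1$.

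The cuspidal components of $E(\phi_s)$ are sums of terms $T_i^\pm(s)$ with $0\leq i\leq r-b$. In $T_i^\pm(s)$, the factor $\tau_b\nu^{\pm s}$ is inserted after the first $i$ factors of the cuspidal datum of $\Pi$. This is the constant term formula \cite{BL24}, since $\Pi$ has cuspidal components only along $Q_{b+1}$. The term $T_0^+$ is the cuspidal component of $\phi_s$, and $T_0^-$ is that of $M(s)\phi_s$. Hence $T_0^+$ is holomorphic, and $T_0^-$ has a pole of order exactly $n$. By the functional equations of intertwining operators,
\[
 T_i^\pm(s)=M_{b,b+i}\Bigl(\pm s+\frac{b+i}2\Bigr)\,T_{i-1}^\pm(s)\qquad(i\geq1).
\]
At $s=b/2$ the arguments are $b+i/2$ and $i/2$. By Lemma~\ref{swap}, all these operators are holomorphic there, and the one leading from $T_0^-$ to $T_1^-$ vanishes. So every term other than $T_0^-$ has a pole of order less than $n$. The value of $(s-b/2)^nE(\phi_s)$ at $s=b/2$ is therefore a nonzero element of $\cE_b$.
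\end{proof}

Let $R$ be any row of length $\lambda$. In $R\perp(-R)$, the diagonal and the antidiagonal are complementary maximal isotropic subspaces. Both are stable under $f_R+f_{-R}$. We may therefore realize $\cE_1$ on the group of $V_0\perp R\perp(-R)$, in such a way that $f_R+f_{-R}$ is a regular nilpotent element of the factor $\GL_\lambda$ of the standard Levi subgroup $\GL_\lambda\times G(V_0)$.

\begin{proposition}\label{nonzero}
The space $\cE_1$ supports $f_0+f_R+f_{-R}$.
\end{proposition}
\begin{proof}
For $\varphi\in\cE_1$, take its constant term to $\GL_\lambda\times G(V_0)$, and apply $\cF_{f_0}$ in the second variable. After removing the modulus character and $\gamma_1$, we get an automorphic form $\Phi$ on $\GL_\lambda(\A)$. Its only cuspidal component is a vector
\[
 \phi\in\Ind\bigl(\tau_1\nu^{-1/2}\otimes\tau_2\nu^{-1}\otimes\dots\otimes\tau_r\nu^{-r/2}\bigr).
\]
By Proposition~\ref{residue} and (D4), we can choose $\varphi$ with $\phi\neq0$. By (F2), it suffices to show that $\Phi$ has a nonzero Whittaker coefficient.

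The exponents are decreasing. So every intertwining operator on this representation is a product of operators $M_{ij}((j-i)/2)$ with $i<j$. If the product is not empty, the first operator applied has $j=i+1$. By Lemma~\ref{swap}, the Eisenstein series of $\phi$ is holomorphic at this point, and its only cuspidal component is $\phi$. It is therefore equal to $\Phi$.

The Whittaker coefficient of this Eisenstein series is $\prod_{i<j}L^S(1+\frac{j-i}2,\tau_i\times\tau_j)^{-1}$ times the Jacquet integral at the places in $S$. The first factor is nonzero. By (L1), the local induced representations are standard modules. The Jacquet integral maps a standard module of $\GL_\lambda$ injectively into the space of Whittaker functions \cite{JS83,Jac09}. Hence the coefficient is nonzero.
\end{proof}

\begin{theorem}\label{descent}
Assume \textup{(D1)--(D4)}. Let $R$ be a row of length $\lambda$, and put $V=V_0\perp R$. In the orthogonal case, assume that $V$ is split. Then $D_{-R}(\cE_1)$ is a nonzero space of cuspidal functions on $G(V)$. Its closure contains an irreducible cuspidal representation that supports $f_0+f_R$ and has parameter
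\[
 \bigoplus_{b=1}^r(\tau_b\otimes\eta)[b]\ (\oplus\,\chi'[1]).
\]
Here $\eta$ is a quadratic character that depends only on $R$ and the family of the group. It is trivial in the orthogonal case.
\end{theorem}

The proof needs the unramified computation of the next section. It is given in Section~\ref{proofdescent}.

\section{Local computations}

\subsection{The unramified case}
Let $\Psi$ be a parameter for $G(V)$ of the form \eqref{param}, and put $d=d(\Psi)$. Assume that $d$ is even if $V$ is symplectic. Let $v$ be a finite place of odd residual characteristic at which all the data are unramified. Let $\Pi_v$ be the irreducible spherical representation with parameter $\Psi_v$.

\begin{proposition}\label{unram}
\begin{enumerate}
\item[(a)] Every nilpotent element $f$ supported by $\Pi_v$ satisfies $f^{d+1}=0$ on $V$.
\item[(b)] Suppose that all $m_j\geq2$, and that $V=R\perp V'$ with $V'$ split and $R$ a row of length $d$. Then every irreducible spherical quotient of $D_R(\Pi_v)$ has parameter
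\[
 \bigoplus_j(\tau_j\otimes\eta)_v[m_j-1]\ (\oplus\,\chi'_v[1]).
\]
Here $\eta$ is $\chi_{-\alpha}$, $\chi_\alpha$ or $1$, according as $G(V)$ is $\Sp$, $\Mp$ or $\SO$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first place $\Pi_v$ in a degenerate principal series. Call a block $\mu[m]$ of $\Psi_v$ \emph{good} if $\mu^2=1$ and $\mu[m]$ has the dual type. The other blocks come in pairs $\mu[m],\mu^{-1}[m]$. There are two unramified characters with $\mu^2=1$, and all good blocks have lengths of the same parity. Pair the good blocks having the same character, as far as possible.

For $\Sp$, the dimension is odd and the determinant is trivial, so exactly one block $1[m]$ remains. For even $\SO$, no block remains, and we set aside the pair that contains $\chi_v[1]$. For odd $\SO$ and for $\Mp$, at most two blocks remain, and for $\Mp$ their number is even. If two remain, pair one of them, say $\mu'[m']$, with the empty block $\mu'[0]$.

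To each pair $\mu[m],\mu^{-1}[m']$ attach the character of $\GL_{(m+m')/2}$ whose Jacquet module has the exponents
\begin{equation}\label{segment}
 \mu\nu^{-(m-1)/2},\ \mu\nu^{-(m-3)/2},\ \dots,\ \mu\nu^{(m'-1)/2}.
\end{equation}
These exponents and their inverses make up the two blocks. Let $\ell$ be the number of pairs. Attach a representation $\delta_0$ to what remains, as in the following table. Here $\spin$ is the spinor norm, and $m=0$ is allowed in the last two lines.
\[
\begin{array}{llll}
 G(V)&\text{remaining blocks}&\delta_0&\ell\\ \hline
 \Sp&1[m]&\text{trivial character of }\Sp_{m-1}&d/2\\
 \text{even }\SO&\chi_v[m]\oplus\chi_v[1]&\chi_v\circ\spin\text{ on }\SO_{m+1}&(d-1)/2\\
 \text{odd }\SO&\mu[m]&\mu\circ\spin\text{ on }\SO_{m+1}&\lfloor d/2\rfloor\\
 \Mp&\chi_\beta[m]&\text{even part of }\omega_\beta\text{ on }\Mp_m&d/2
\end{array}
\]
Let $I$ be induced from the $\ell$ characters and $\delta_0$. Its spherical subquotient has parameter $\Psi_v$, so it is $\Pi_v$.

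(a) The inducing parabolic subgroup stabilizes a flag in $V$ with at most $2\ell+1\leq d+1$ graded pieces. If $\delta_0$ is a character, (F3) gives $f^{2\ell+1}=0$.

The other case is that of $\Mp$ with two remaining blocks. By (F3), we may assume that $f$ preserves the flag and is zero on all graded pieces except the middle one. There it acts by an element $x_0$ in the closure of the minimal orbit belonging to $\omega_\beta$. For $y\in V$, let $u$ be the image of $f^\ell y$ in the middle piece. Then
\[
 \langle f^{2\ell+1}y,y\rangle=(-1)^\ell\langle x_0u,u\rangle\in c\beta F_v^2,
\]
where $c\neq0$ does not depend on $\beta$. We may also interchange the roles of the two remaining blocks. This gives the same conclusion with $\beta$ multiplied by a nonsquare unit. So the symmetric form $\langle f^{2\ell+1}y,y'\rangle$ vanishes, and $f^{2\ell+1}=0$.

(b) In the case of $\Mp$ with two remaining blocks, choose $I$ so that $\beta/\alpha$ is not a square. The block paired with the empty block then has character $\mu'=\chi_\alpha$.

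By (a), Lemma~\ref{tower}(b) applies to $\Pi_v$. Take $X$ maximal isotropic in $V'$, and put $k=\dim X$ and $G_0=G(X^\perp/X)$. Then $f_R$ is regular in $G_0$, and $D_R$ is a Whittaker functor on $G_0$. The rank of $G_0$ is $\ell+1$ for even $\SO$, and $\ell$ otherwise. By the lemma, every exponent of $D_R(\Pi_v)$ along the Borel subgroup is $\eta\nu^{1/2}$ times an exponent of $\GL_1^k$ on a generic subquotient of the Jacquet module of $I$ to $\GL_1^k\times G_0$.

We apply the geometric lemma. Each term in it assigns an interval of each list \eqref{segment} to $G_0$. The exponents before this interval go to $\GL_1^k$, and those after it go to $\GL_1^k$ inverted. The term also assigns a final interval of the exponents of $\delta_0$ to $G_0$, and the others go to $\GL_1^k$ unchanged.

By heredity of Whittaker models, a generic term assigns to $G_0$ at most one exponent from each list \eqref{segment}. It assigns no exponent of $\delta_0$, except possibly the last one in the even orthogonal case. For $\Mp$, this uses the fact that $\omega_\beta$ on $\Mp_2$ is not generic for $\psi(\alpha\,\cdot)$. Comparing with the rank of $G_0$, we see that all these bounds are attained.

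Remove one exponent from \eqref{segment}, invert the later ones, and multiply everything by $\nu^{1/2}$. Whichever exponent is removed, the result is, up to inverses,
\[
 \mu\nu^{-(m-2)/2},\ \dots,\ \mu\nu^{(m'-2)/2}.
\]
For $m'\geq1$, the pair therefore contributes $\eta\mu[m-1]\oplus\eta\mu^{-1}[m'-1]$. A pair with an empty block occurs only for $\Mp$, and there $\eta\mu'=1$. Together with the additional trivial character in the parameter for $\Sp$, it contributes $\eta\mu'[m'-1]$.

It remains to consider $\delta_0$, with leading block $\mu[m]$. If the dual type is orthogonal, the exponents that go to $\GL_1^k$ are $\mu\nu^{-(m-1)/2},\dots,\mu\nu^{-1}$. They contribute $\eta\mu[m-1]$. If the dual type is symplectic and $m>0$, they are $\mu\nu^{-(m-1)/2},\dots,\mu\nu^{-1/2}$. They contribute $\eta\mu[m-1]\oplus\eta\mu[1]$. For $\Mp$ with $m=0$, the additional trivial character is left over.

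In every case, each block of $\Psi_v$ is shortened by one and twisted by $\eta$. One further character appears exactly when the dual type of $G(V')$ is orthogonal. The determinant shows that it is $\chi'_v$.
\end{proof}

\subsection{The ramified and Archimedean places}
We now construct ladders. The Archimedean components will give (L2), and the ramified components will give (L3). Write $\eps$ for the root number at $s=\frac12$, and $a(\cdot)$ for the conductor exponent.

Let $E_v/F_v$ be an unramified quadratic extension, and let $\delta\in E_v$ be a unit of trace zero. Suppose that a character $\theta$ of $E_v^\times$ restricts to the quadratic character of this extension. Then $\Ind\theta$ is symplectic, and
\begin{equation}\label{FQ}
 \eps(\Ind\theta)=(-1)^{a(\theta)}\theta(\delta).
\end{equation}
Indeed, $\theta$ is the unramified quadratic twist of a character trivial on $F_v^\times$. The root number of the latter is its value at $\delta$, by Fr\"ohlich and Queyrut \cite{FQ73}. We call a character of $E_v^\times$ \emph{regular} if it is tame and its square is ramified.

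\begin{lemma}\label{twist}
Let $A$ be a symplectic representation of the Weil group of a number field $K$. Suppose that at a place $w_0$ of odd residual characteristic, $A$ is the sum of an unramified representation and $\Ind\theta$, with $\theta$ regular as in \eqref{FQ}. Then there is a quadratic character $\eta$ of $K$, trivial at any given finite set of other places, with $\eps(A\otimes\eta)=-\eps(A)$.
\end{lemma}
\begin{proof}
By the product formula, $\eps(A\otimes\eta)$ is the product of the signs $\eps(A_w\otimes\eta_w)\eta_w(-1)^{\dim A/2}$. Such a sign is independent of $\eta_w$ if $A_w$ is the sum of a representation and its dual. This holds when $A_w$ is unramified. At $w_0$, the character $\theta\cdot(\eta_{w_0}\circ N)$ has conductor exponent one. So by \eqref{FQ} the sign is a constant times $\eta_{w_0}(\delta^2)$, where $\delta^2$ is a nonsquare unit. Take $\eta$ ramified at $w_0$, and trivial at the given places, at infinity, and at the other ramified places of $A$.
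\end{proof}

\begin{proposition}\label{ladders}
Let degrees $d_1,\dots,d_r\geq2$ and alternating types be given. Assume that at most one degree is odd, and that its type is orthogonal. Then one can choose $\tau_r,\dots,\tau_1$ successively, with these degrees and types, so that they form a ladder and
\[
 L(\tfrac12,\tau_b\otimes\xi_b)\neq0\quad\text{for every symplectic }\tau_b .
\]
Here $\xi_b$ is any character with $\xi_b^2=1$, and it may depend on $\tau_{b+1},\dots,\tau_r$. If $d_{b+1}$ is odd, we require $\xi_b=\omega_{\tau_{b+1}}$.
\end{proposition}

\begin{proof}
Fix distinct finite places $v_1,\dots,v_r$, with $v_b\mid2$ exactly when $d_b$ is odd. Fix a totally imaginary quadratic extension $E/F$ in which they are all inert. Let $K_b/F$ be a cyclic extension in which they all split completely, of degree $d_b/2$ if $d_b$ is even and of degree $d_b$ otherwise.

If $d_b$ is even, put $\rho_b=\Ind_{EK_b}^F\mu$. Here $\mu$ is a Hecke character whose restriction to the ideles of $K_b$ is the quadratic character of $EK_b/K_b$ in the symplectic case, and is trivial in the orthogonal case. Such characters form a torsor under the dual of the compact group $\A_{EK_b}^\times/(EK_b)^\times\A_{K_b}^\times$. Characters of closed subgroups extend, so we may prescribe $\mu$ at finitely many nonsplit places and on the unit circles at infinity. If $d_b$ is odd, put $\rho_b=\Ind_{K_b}^F\mu$ with $\mu$ quadratic. We impose three conditions.
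\begin{enumerate}
\item[(i)] At infinity, $\mu$ is $z^{\pm k_b}$ on each unit circle. The integers $k_b\geq0$ are odd in the symplectic case and even otherwise, and $k_b=0$ if $d_b$ is odd. They satisfy $|k_i-k_j|>r$ for $i\neq j$.
\item[(ii)] If $d_b$ is even, then $\mu$ is regular at one place above $v_b$ and unramified at the others. If $d_b$ is odd, its components above $v_b$ are $\chi_u,\chi_\varpi,\chi_{u\varpi},1,\dots,1$. Here $\varpi$ is a uniformizer, and $u$ is a unit for which $\chi_u$ is ramified.
\item[(iii)] If $b>1$, then $\mu$ is unramified above $v_{b-1}$.
\end{enumerate}

By (ii), $\rho_b$ is irreducible. Cyclic automorphic induction \cite{AC89,Hen12} gives a cuspidal representation $\tau_b$ with these local parameters, and it has the required type. Condition (L1) follows from (i) and the boundedness of $\rho_b$. At a finite place, the poles of $L_v(s,\rho_i\otimes\rho_j)$ lie on $\Re(s)=0$. At an Archimedean place they lie in $\Re(s)<-r/2$, by (i). This gives (L2). For (L3) we arrange that $\eps(\rho_b\otimes\rho_{b+1})=-1$ for $b<r$.

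Suppose that $d_b$ is odd. This root number is that of $\rho_{b+1}|_{K_b}\otimes\mu$. Take $\mu$ trivial above $v_{b+1}$. If the sign is wrong, apply Lemma~\ref{twist} at a place above $v_{b+1}$.

Suppose that $d_b$ is even. Put $B=\rho_{b+1}$ if $d_{b+1}$ is even, and $B=\rho_{b+1}\oplus\xi_b$ otherwise. Then $\dim B$ is even, and
\begin{equation}\label{product}
 \eps(\rho_b\otimes B)=\prod_w\eps(\Ind\mu_w\otimes B_w),
\end{equation}
where $w$ runs over the places of $K_b$. If $w$ splits in $EK_b$, the factor is $\det B_w(-1)$. If $w$ is finite and inert and $B_w$ is unramified, the factor is $1$. Indeed, $\Ind\mu_w$ then has even conductor exponent, and its root number is $\pm1$. So \eqref{product} depends only on the components of $\mu$ at finitely many nonsplit places. We fix all of them except one, at a place $w$ above $v_{b+1}$, and show that the factor at $w$ takes both signs.

If $d_{b+1}$ is even, then $B_w$ is the sum of $\Ind\theta$, with $\theta$ regular, and an unramified representation of even dimension. By \eqref{FQ}, the factor is $(-1)^{a(\mu_w\theta)+a(\mu_w\theta^{-1})}$. This is $1$ if $a(\mu_w)\geq2$. It is $-1$ if $\mu_w$ is the unramified quadratic twist of $\theta$.

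If $d_{b+1}$ is odd, then $B_w$ is the sum of $\chi_u$, $\chi_\varpi$, $\chi_{u\varpi}$ and $d_{b+1}-2$ trivial characters. By \eqref{FQ}, the factor is $(-1)^{\sum a(\mu_w\cdot\beta\circ N)}$, where $\beta$ runs over these characters. This is $1$ if $a(\mu_w)$ is large. Since $v_{b+1}\mid2$, the conductor exponents of the three nontrivial characters are at least two, and their sum is even. So the factor is $-1$ if $a(\mu_w)=1$.

We may therefore assume $\eps(\rho_b\otimes B)=-1$. If $\rho_b$ is orthogonal, then $B=\rho_{b+1}$, and the choice of $\rho_b$ is complete.

Let $\rho_b$ be symplectic, where now $b=r$ is allowed. Put $A=\Ind_{EK_b}^{K_b}\mu\otimes\xi_b$. By Lemma~\ref{twist} at the regular place above $v_b$, a quadratic twist makes $\eps(A)=1$. The representation $A$ corresponds to a cuspidal representation of $\mathrm{PGL}_2(\A_{K_b})$. Such a representation with root number $1$ has a quadratic twist with nonzero central value, by a character trivial at any given finite set of places \cite[Theorem~B]{FH95}. After this second twist, $L(\frac12,\rho_b\otimes\xi_b)\neq0$.

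We choose both twists trivial at all the other places where $\mu$ was prescribed, so (i)--(iii) are preserved. By (iii) for $\rho_{b+1}$, the representation $B$ is unramified at $v_b$. So \eqref{product} is unchanged. Since $\eps(\rho_b\otimes\xi_b)=1$, we obtain $\eps(\rho_b\otimes\rho_{b+1})=-1$.
\end{proof}

\section{Proof of the descent theorem and applications}

\subsection{Proof of the descent theorem}\label{proofdescent}

\begin{proof}[Proof of Theorem~\ref{descent}]
By \eqref{drop} and Proposition~\ref{unram}(a), $\cE_1$ supports no row of length $\lambda+2$. For the same reason, $\cE_b$ supports no row of length $\lambda$ when $b\geq2$.

Let $X\subset V$ be a nonzero isotropic subspace. The forms in $\cE_1$ have cuspidal components only along $Q_1$. So their constant terms along $N_X$ vanish unless $\dim X=d_1+\dots+d_{b-1}$ for some $b\geq2$. In that case \eqref{exponent} shows that the constant terms lie in $\cE_b$, as functions on the classical factor of the Levi subgroup. They are then annihilated by $D_{-R}$. By Lemma~\ref{tower}(a), the functions in $D_{-R}(\cE_1)$ are cuspidal. They have uniform moderate growth, so they are rapidly decreasing, together with all their derivatives.

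By Proposition~\ref{nonzero} and Lemma~\ref{composite}, there is an irreducible $\Pi\subset\cE_1$ such that $D_{-R}(\Pi)$ supports $f_0+f_R$. The cuspidal spectral expansion of a function in $D_{-R}(\Pi)$ converges uniformly on compact sets. Hence some irreducible summand $\pi$ of the closure of $D_{-R}(\Pi)$ supports $f_0+f_R$. The projection onto $\pi$ shows that $\pi_v$ is a quotient of $D_{-R}(\Pi_v)$ at every finite place. Proposition~\ref{unram}(b) gives the parameter of $\pi$.
\end{proof}

\subsection{Maximal Fourier coefficients on classical groups}
We prove Theorem~\ref{thmB}, together with Theorem~\ref{thmA} in types $B$, $C$ and $D$. Let $\lambda_1>\dots>\lambda_c$ be the partition of $\cO$, and put $\lambda_{c+1}=0$.

In the symplectic case, the given element $f$ decomposes the space into rows $R_1,\dots,R_c$ of these lengths. In the orthogonal case, choose such rows with anisotropic kernels $\langle1\rangle$ and $\langle-1\rangle$ alternately. Put
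\[
 V_j=R_j\perp\dots\perp R_c,\qquad f_j=f_{R_j}+\dots+f_{R_c}.
\]
All the spaces $V_j$ are split. In the symplectic case, let $G(V_1)$ be the desired group, and let the groups $G(V_j)$ alternate between $\Sp$ and $\Mp$.

Put $d_b=\lambda_b-\lambda_{b+1}$. In the orthogonal case, change the last two values to
\[
 d_{c-1}=\lambda_{c-1}-\lambda_c+1,\qquad d_c=\lambda_c-1,
\]
and omit the index $c$ if $\lambda_c=1$. Give the index $b$ the dual type of $G(V_b)$. These degrees and types satisfy the hypotheses of Proposition~\ref{ladders}.

We construct, by downward induction on $j$, an irreducible cuspidal representation $\sigma_j$ of $G(V_j)$ that supports $f_j$ and has parameter
\begin{equation}\label{sigmaj}
 \bigoplus_{b\geq j}(\tau_b\otimes\eta_j)[b-j+1]\ (\oplus\,\chi_j[1]).
\end{equation}
Here $\eta_j$ is quadratic, and it is trivial in the orthogonal case. The $\tau_b$ are chosen along the way by Proposition~\ref{ladders}.

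In the symplectic case, start with the one-dimensional representation of $G(V_{c+1})$, where $V_{c+1}=0$. In the orthogonal case, start with $j=c$. If $\lambda_c=1$, the group $G(V_c)$ is trivial. If $\lambda_c\geq3$, let $\sigma_c$ be a generic cuspidal representation of $\SO_{\lambda_c}$ whose weak lift is the symplectic representation $\tau_c$. It exists by \cite[Theorem~3.1]{GRS11}.

Suppose that $\sigma_j$ has been constructed and $j\geq2$. Choose $\tau_{j-1}$, with $\xi_{j-1}=\eta_j\chi_j$ if it is symplectic. When $d_j$ is odd, this character is $\omega_{\tau_j}$, as Proposition~\ref{ladders} requires. The ladder $(\tau_b\otimes\eta_j)_{b\geq j-1}$ has total degree $\lambda_{j-1}$. Together with $\sigma_j$ and $f_j$, it satisfies (D1)--(D4). Theorem~\ref{descent}, applied with the row $R_{j-1}$, gives $\sigma_{j-1}$.

Put $\pi=\sigma_1$. It is cuspidal and supports $f_1\in\cO$. It remains to bound the orbits that it supports. There is nothing to prove if $c=1$. Otherwise, choose a finite place $v$ at which $\pi_v$ is spherical with parameter \eqref{sigmaj}, and at which all the characters $\omega_{\tau_b}$ are trivial. At this place the Satake characters of each $\tau_b$ form pairs $\mu,\mu^{-1}$, with one trivial character left over when $d_b$ is odd.

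As in the proof of Proposition~\ref{unram}, $\pi_v$ is then a subquotient of a representation induced from a character of the Levi subgroup
\[
 \prod_b\GL_b^{\,d_b/2}\quad\text{in the symplectic case},\qquad \prod_b\GL_b^{\lfloor d_b/2\rfloor}\times\SO_c\quad\text{in the orthogonal case}.
\]
In both cases, the corresponding flag in $V_1$ has exactly $\lambda_b-\lambda_{b+1}$ graded pieces of dimension $b$. These dimensions form the transpose of the partition $(\lambda_1,\dots,\lambda_c)$. A nilpotent operator that preserves such a flag and is zero on its graded pieces has Jordan type at most $(\lambda_1,\dots,\lambda_c)$ in the dominance order. By (F3), $\pi$ is attached to $\cO$.

This proves Theorem~\ref{thmB}, and it proves the analogue of Theorem~\ref{thmA} for split special orthogonal groups. Pulling back to the spin group preserves cuspidality and the coefficients \eqref{fc}. An irreducible summand that supports $f_1$ gives Theorem~\ref{thmA} in types $B$ and $D$.

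\subsection{Exceptional groups}
In the remaining types, Theorem~\ref{thmA} follows by combining known results. Choose a finite place $v$ of large residual characteristic, with residue field $\mathbb F_q$. Let $M$ be the reductive quotient of a maximal parahoric subgroup of $G(F_v)$. Let $\varsigma$ be an irreducible cuspidal representation of $M(\mathbb F_q)$, with Kawanaka wave-front set $\cO_M$. The representation compactly induced from $\varsigma$ is irreducible and supercuspidal. Its geometric wave-front set is the $G$-saturation of $\cO_M$; see \cite[\S5]{AGS}, \cite[\S2.5]{CMO} and \cite{Oka}.

By the tables in \cite{Som98}, every distinguished orbit is regular, or is one of $E_6(a_1)$, $E_7(a_1)$, $E_7(a_2)$, $E_8(a_1)$, $E_8(a_2)$, or is one of the following saturations.
\[
\begin{array}{ll|ll|ll}
 G_2(a_1)&A_2& E_7(a_4)&D_6(a_1)+A_1& E_8(b_5)&E_6+A_2\\
 F_4(a_1)&B_4& E_7(a_5)&A_5+A_2& E_8(a_6)&A_8\\
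 F_4(a_2)&C_3+A_1& E_8(a_3)&E_7+A_1& E_8(b_6)&E_6(a_1)+A_2\\
 F_4(a_3)&A_2+\tilde A_2& E_8(a_4)&D_8& E_8(a_7)&2A_4\\
 E_6(a_3)&A_5+A_1& E_8(b_4)&E_7(a_1)+A_1&&\\
 E_7(a_3)&D_6+A_1& E_8(a_5)&D_8(a_1)&&
\end{array}
\]
So on each simple factor of $M$ we need the unique orbit of codimension $2a$ in the nilpotent cone. Here $a=0$, or $a=1$ in types $D_6,D_8,E_6,E_7,E_8$, or $a=2$ in types $E_7,E_8$.

In such a factor, take a twisted Levi subgroup $L$ over $\mathbb F_q$ with anisotropic centre and with derived group of type $({}^2A_2)^a$. For $a=0$ take a Coxeter torus. For $a>0$, outside type $E_6$, twist a Levi subgroup of type $aA_2$ by the element $-1$ of the Weyl group. In type $E_6$ use the subsystem $3A_2$. Twist by an element that is $-1$ on the first factor and interchanges the other two, with square a Coxeter element on each of them.

Twist the cuspidal unipotent character of $L(\mathbb F_q)$ by a linear character in general position, and apply Lusztig induction. Up to sign, the result is irreducible and cuspidal \cite[Chapter~3]{GM20}. The cuspidal unipotent character of ${}^2A_2$ has Lusztig invariant $a=1$. So the wave-front set of the result has codimension $2a$ \cite[\S\S10--11]{Lus92}.

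We thus obtain a supercuspidal representation $\pi_v$ with geometric wave-front set $\cO$. By \cite{MW87}, it supports an element $f\in\cO(F_v)$, and no element outside the closure of $\cO$. We may conjugate $f$ into $\fg_{-2}(F_v)$ for the dominant neutral element. Its orbit under the Levi subgroup is open there, so we may assume that $f$ is $F$-rational.

A supercuspidal representation with a nonzero $(N_f,\psi_f)$-functional is the local component of an irreducible cuspidal representation on which $\cF_f$ is nonzero \cite[Theorem~4.1]{PSP08}. That representation is attached to $\cO$. Type $A$ is included in this argument, since its only distinguished orbit is the regular one. This completes the proof of Theorem~\ref{thmA}.

\begin{remark}
The necessary condition of \cite{GGS21} also allows certain rational forms of orbits that are not distinguished. For $\Sp_{2n}$, these have repeated even parts whose quadratic forms are anisotropic. We do not treat them. Adding a second row of the same length corresponds to $d_1=0$. The inequality in \eqref{drop} then fails, and the zeros \eqref{zeros} no longer force the descent to be cuspidal.
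\end{remark}

\end{document}
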